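\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Symmetry breaking for Dirac equations]{Symmetry breaking for Dirac equations with Soler nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the spherically symmetric solitary waves $e^{-i\omega x^0}\psi(x)$ of the equation
\[
 i\sum_{\mu=0}^3\gamma^\mu\partial_\mu\Psi-\Psi+|\overline\Psi\Psi|^{\kappa-1}(\overline\Psi\Psi)\Psi=0,
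 \qquad 0<\kappa\leq1,
\]
are not ground states when $\omega>0$ is small. This includes the cubic model of Soler. We construct axially symmetric waves which lower the action at fixed frequency by an asymptotic factor of at least $2$, and the energy at fixed charge by an asymptotic factor of at least $2^{1/3}$. The cubic term is supercritical, and the construction rests on an a priori bound for axially symmetric solutions. For $\kappa<1/2$ and small $\omega$, we show that the ground states have no axis of symmetry. The same holds for the soliton bag model at strong coupling.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the shape of the ground state in the Soler model \cite{soler}, one of the simplest Lorentz invariant models of a self-interacting fermion. In units where the mass is $1$, the field $\Psi:\R^4\to\C^4$ satisfies
\begin{equation}\label{eq:field}
 i\sum_{\mu=0}^3\gamma^\mu\partial_\mu\Psi-\Psi+F(\overline\Psi\Psi)\Psi=0,
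 \qquad F(s)=|s|^{\kappa-1}s.
\end{equation}
We take $0<\kappa\leq1$; Soler's own model is the cubic one, $\kappa=1$. Here $\overline\Psi\Psi=(\Psi,\beta\Psi)$, $\gamma^0=\beta$ and $\gamma^k=\beta\alpha_k$, where
\[
 \beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad
 \alpha_k=\begin{pmatrix}0&\sigma_k\\ \sigma_k&0\end{pmatrix},
\]
and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. A stationary state $\Psi=e^{-i\omega x^0}\psi(x)$ solves \eqref{eq:field} when
\begin{equation}\label{eq:stat}
 -i\alpha\cdot\nabla\psi+\beta\psi-F(\overline\psi\psi)\beta\psi=\omega\psi
 \quad\text{in }\R^3 .
\end{equation}
Its charge, energy and action are
\[
 Q=\int|\psi|^2,\qquad
 E=\int\Big((\psi,-i\alpha\cdot\nabla\psi)+\overline\psi\psi-\frac{|\overline\psi\psi|^{\kappa+1}}{\kappa+1}\Big),
 \qquad S=E-\omega Q .
\]

Since the work of Finkelstein, LeLevier and Ruderman \cite{FLR}, Wakano \cite{wakano} and Soler \cite{soler}, such equations have mostly been studied through the ansatz
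\begin{equation}\label{eq:ansatz}
 \psi(x)=\begin{pmatrix}v(r)\,e\\ iu(r)\,(\sigma\cdot x/r)\,e\end{pmatrix},
 \qquad r=|x|,\quad e=\begin{pmatrix}1\\0\end{pmatrix},
\end{equation}
which turns them into ordinary differential equations. Cazenave and V\'azquez \cite{CV} obtained by shooting a solution without nodes for each $\omega\in(0,1)$. It is customarily called the ground state. More general nonlinearities and excited states were treated in \cite{merle,BCDM}, and singular nonlinearities, which model the confinement of quarks, in \cite{BCV,LT1}. Esteban and S\'er\'e \cite{ES} introduced a variational approach. It dispenses with \eqref{eq:ansatz} for certain nonlinearities of subcritical growth, but relies on it in the cubic case. We refer to \cite{ELS} for a survey, and to \cite{BCK} for recent work on the stability of the solutions \eqref{eq:ansatz}.

These results leave open whether the ansatz contains the state of lowest energy. Le Treust \cite{LT2} points out that physicists generally take this for granted and that a proof is lacking. For Schr\"odinger equations the corresponding fact follows from rearrangement inequalities, which are not available here.

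The work closest to ours is that of Gontier and Van Den Bosch \cite{GV}. They construct solutions without any symmetry assumption by optimizing an eigenvalue over scalar potentials, in the subcritical range, which is $\kappa<1/2$ in $\R^3$ and $\kappa<1$ in $\R^2$. They observe non-radial optimizers numerically in the plane. In $\R^3$, they conjecture that a scalar potential can create a zero mode, and they show that such a potential cannot be radial.

We shall use the following terms.
\begin{defn}
A \emph{solitary wave} is a nonzero solution $\psi\in H^1(\R^3,\C^4)$ of \eqref{eq:stat} with $\omega>0$. It is \emph{radial} if $\overline\psi\psi$ is invariant under all rotations about some point, and \emph{axial} if $\overline\psi\psi$ is invariant under all rotations about some line. It is an \emph{action ground state} if it minimizes $S$ among the solitary waves with the same frequency, and an \emph{energy ground state} if it minimizes $E$ among those with the same charge.
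\end{defn}
Every solitary wave of the form \eqref{eq:ansatz} is radial, whatever its number of nodes.

We show that the ansatz misses the ground state at low frequency. The reason is geometric. For small $\omega$, a radial wave needs a layer near a sphere of radius at least $1/\omega$ in which the effective mass $1-F(\overline\psi\psi)$ is negative. Each face of this layer carries a massless fermion, as in \cite{JR,SLAC,MOP}. One face would be enough. If we keep only half of the layer, its two faces join along the rim into a single sphere of the same radius. The frequency is then almost unchanged, and the action is halved.

The main difficulty is to turn this competitor into a solution. The energy space $H^{1/2}(\R^3)$ embeds in $L^3$ but not in $L^4$, so the cubic problem is supercritical. Under axial symmetry it is still critical away from the axis and supercritical on it. We truncate the nonlinearity and prove that the solutions of the truncated problem are bounded in terms of their charge alone (Proposition \ref{prop:bound}).

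We now state the results. We set $\Lambda=(1+\kappa)^{1/\kappa}$, so that $\Lambda=2$ in the cubic model.
\begin{thm}\label{thm:main}
Let $0<\kappa\leq1$.
\begin{enumerate}[(i)]
\item For every $\omega\in(0,1)$ there is a bounded axial solitary wave $\psi_\omega$ of frequency $\omega$ such that, as $\omega\to0$,
\[
 S(\psi_\omega)\leq(2\pi\Lambda+o(1))\frac{|\log\omega|}{\omega^2},
 \quad\text{whereas}\quad
 S(\psi)\geq(4\pi\Lambda-o(1))\frac{|\log\omega|}{\omega^2}
\]
for all radial solitary waves $\psi$ of frequency $\omega$.
\item For every large $q$ there is a bounded axial solitary wave $\psi^q$ of charge $q$ such that, as $q\to\infty$,
\[
 E(\psi^q)^3\leq\Big(\frac{9\pi\Lambda}2+o(1)\Big)q^2\log q,
 \quad\text{whereas}\quad
 E(\psi)^3\geq(9\pi\Lambda-o(1))q^2\log q
\]
for all radial solitary waves $\psi$ of charge $q$.
\item There is $\omega_0>0$ such that no radial solitary wave of frequency $\omega<\omega_0$ is a ground state, in either sense.
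\end{enumerate}
The terms $o(1)$ do not depend on $\psi$. If $\kappa=1$, the waves $\psi_\omega$ and $\psi^q$ are smooth.
\end{thm}

In the subcritical range, action ground states exist by \cite{GV}, and they lose the axial symmetry as well.
\begin{thm}\label{thm:finite}
Let $0<\kappa<1/2$. The action of the action ground states stays bounded as $\omega\to0$, whereas $S\geq c/\omega$ for all axial solitary waves of small frequency. For small $\omega$, if $\psi$ is an action ground state, only finitely many isometries of $\R^3$ preserve $\overline\psi\psi$.
\end{thm}

This depends on a linear result, which contains Conjecture 1.3 of \cite{GV}.
\begin{thm}\label{thm:zero}
For every $\delta>0$ there is $V\in C_c^\infty(\R^3)$ with $0\leq V\leq1+\delta$ such that $-i\alpha\cdot\nabla+(1-V)\beta$ has a nontrivial kernel in $H^1(\R^3,\C^4)$. This is false for $\delta=0$.
\end{thm}
The authors of \cite{GV} report that an AI system seems to have found a potential with a zero mode, and they defer its construction to a later paper. We have not seen that construction, and we claim no priority for the bare existence of a zero mode.

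Theorem \ref{thm:zero} also shows that the ground state of the Friedberg--Lee soliton bag model \cite{FL}, constructed in \cite{LT2}, has no axis of symmetry at strong coupling (Corollary \ref{cor:bag}). In the plane, we prove the symmetry breaking observed numerically in \cite{GV} (Theorem \ref{thm:plane}).

We do not claim that the waves of Theorem \ref{thm:main} are themselves ground states; for $\kappa<1/2$ and small $\omega$, the wave $\psi_\omega$ is not an action ground state. Our arguments also need the effective mass to change sign. They do not apply to the fractional bag model of \cite{BCV,LT1}, where it is positive.

Section \ref{sec:prelim} contains the notations and introduces the truncated problem. In Section \ref{sec:shapes} we compare the sphere with the half-sphere. The a priori bounds are proved in Section \ref{sec:bounds}, and Theorem \ref{thm:main} in Section \ref{sec:exist}. Section \ref{sec:zero} is devoted to zero modes and their consequences, and Section \ref{sec:plane} to the planar model. Two calculations are left to the appendix.

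\section{Notations and preliminary results}\label{sec:prelim}
We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and we set
\[
 p=1+\frac1\kappa\geq2,\qquad P(V)=\frac1p\int|V|^p,\qquad s=\overline\psi\psi .
\]

\subsection{Scalar potentials}
For a real function $V$, let $M=1-V$ and
\[
 H_V=-i\alpha\cdot\nabla+M\beta,\qquad A_V=\sigma\cdot\nabla+M,\qquad A_V^*=-\sigma\cdot\nabla+M .
\]
A solitary wave solves $H_V\psi=\omega\psi$ with $V=F(s)\in L^p$. Taking the scalar product with $\psi$ gives
\begin{equation}\label{eq:SE}
 S=P(V),\qquad E=\omega Q+P(V).
\end{equation}

As in \cite{LT2}, we use the supersymmetric form of $H_V$. If $\psi_1,\psi_2$ are the upper and lower halves of $\psi$, put $\varphi=\psi_1-i\psi_2$ and $\chi=\psi_1+i\psi_2$. Then $2|\psi|^2=|\varphi|^2+|\chi|^2$, $s=\re(\chi,\varphi)$, and $H_V\psi=\omega\psi$ reads
\begin{equation}\label{eq:susy}
 A_V\varphi=\omega\chi,\qquad A_V^*\chi=\omega\varphi .
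\end{equation}
If $V\in L^r$ with $3<r<\infty$, then $H_V$ is self-adjoint on $H^1$, with essential spectrum $\R\setminus(-1,1)$; see \cite{thaller}. The map $\varphi\mapsto\sigma_2\overline\varphi$, where the bar is here complex conjugation, exchanges $A_V$ and $A_V^*$. Hence
\[
 \lambda(V):=\operatorname{dist}(0,\operatorname{spec}H_V)
 =\inf\{\|A_V\varphi\|:\varphi\in H^1,\ \|\varphi\|=1\},
\]
and the infimum is attained when it is less than $1$. Note that $\|A_0\varphi\|=\|\varphi\|_{H^1}$.

The following virial identity is proved in the appendix.
\begin{lem}\label{lem:virial}
Let $V$ be bounded and let $\psi\in H^1$ solve $H_V\psi=\omega\psi$. If $V\nabla s=\nabla G$ for some $G\in W^{1,1}(\R^3)$, then
\[
 \omega Q=\int(s+2Vs-3G).
\]
\end{lem}

\subsection{Axial symmetry}
Let $(\rho,\vartheta,z)$ be cylindrical coordinates and let $\Pi=\{(\rho,z):\rho>0\}$. \emph{Integrals and norms over subsets of $\Pi$ are taken with respect to $d\rho\,dz$.} We call $V$ axial if it does not depend on $\vartheta$. Then $A_V$ preserves each of the mutually orthogonal sectors
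\[
 \varphi=\big(a(\rho,z)e^{i(j-1/2)\vartheta},\ b(\rho,z)e^{i(j+1/2)\vartheta}\big),
 \qquad j\in\mathbb Z+\tfrac12 ,
\]
and it maps the profile $(a,b)$ to
\begin{equation}\label{eq:profile}
 f=\partial_za+\partial_\rho b+\frac{j+\frac12}\rho b+Ma,\qquad
 g=\partial_\rho a-\partial_zb-\frac{j-\frac12}\rho a+Mb .
\end{equation}
The principal part $\mathcal D=\sigma_1\partial_\rho+\sigma_3\partial_z$ is a Cauchy--Riemann operator: for real $a,b$, the components of $\mathcal D(a,b)$ are the real and imaginary parts of $(\partial_z+i\partial_\rho)(a-ib)$.

The constant in the next inequality does not depend on the potential.
\begin{lem}\label{lem:hardy}
Let $V\in L^r$ be axial, with $r>3$. For all $\varphi\in H^1$,
\[
 \int\frac{|\varphi|^2}\rho\,dx\leq2\|\varphi\|\,\|A_V\varphi\| .
\]
Consequently, if $H_V\psi=\omega\psi$ with $\omega\geq0$, then $\int\rho^{-1}|\psi|^2dx\leq2\omega Q$.
\end{lem}
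\begin{proof}
The mass cancels in the following consequence of \eqref{eq:profile}:
\[
 \rho\re(\overline bf-\overline ag)
 =\partial_z\re(\rho\,\overline ab)+\tfrac12\partial_\rho\big(\rho(|b|^2-|a|^2)\big)+j(|a|^2+|b|^2).
\]
For $\varphi\in C_c^\infty$ we integrate over $\Pi$, use $|j|\geq1/2$ and sum over the sectors. The general case follows by density. The same computation applies to $A_V^*$, and \eqref{eq:susy} gives the last statement.
\end{proof}

\subsection{The truncated problem}
Let $\mathcal S$ be the real space of the $\varphi\in H^1(\R^3,\C^2)$ which belong to the sector $j=1/2$ and have a real profile. For $K\geq3$, let
\[
 F_K(t)=\max(-K,\min(K,F(t))),\qquad G_K(t)=\int_0^tF_K .
\]
We have $tF_K(t)-G_K(t)=|F_K(t)|^p/p$.

\begin{defn}
A \emph{$K$-solution} is a nonzero $\psi$ with $\varphi,\chi\in\mathcal S$ such that $H_V\psi=\omega\psi$, where $V=F_K(s)$ and $0<\omega<1$.
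\end{defn}
Since $V$ is bounded, a $K$-solution belongs to $W^{1,6}(\R^3)$. So it is continuous and tends to zero at infinity. We denote by $(a_1,b_1)$ and $(a_2,b_2)$ the profiles of $\varphi$ and $\chi$. They satisfy
\begin{equation}\label{eq:system}
\left\{\begin{aligned}
 \partial_za_1+\partial_\rho b_1+b_1/\rho+Ma_1&=\omega a_2,&
 \partial_\rho a_1-\partial_zb_1+Mb_1&=\omega b_2,\\
 \partial_za_2+\partial_\rho b_2+b_2/\rho-Ma_2&=-\omega a_1,&
 \partial_\rho a_2-\partial_zb_2-Mb_2&=-\omega b_1,
\end{aligned}\right.
\end{equation}
and $s=a_1a_2+b_1b_2$. From now on we write
\[
 a=(a_1,a_2),\quad b=(b_1,b_2),\quad Y=(a_1,b_1,a_2,b_2),\quad X=a_2b_1-a_1b_2 .
\]
Then $|Y|^2=2|\psi|^2$ and $|X|\leq|a||b|$. System \eqref{eq:system} and Lemma \ref{lem:hardy} give
\begin{equation}\label{eq:flux}
 \partial_z(a\cdot b)+\tfrac12\partial_\rho(|b|^2-|a|^2)+\frac{|b|^2}\rho=2\omega X,
 \qquad \int_\Pi|Y|^2\leq Q .
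\end{equation}

\begin{lem}\label{lem:local}
There are absolute constants $\epsilon_0,C>0$ with the following property. Let $\Delta\subset\Pi$ be a disc of radius $r\leq1$ whose center is at distance at least $3r$ from the axis, and let $2\Delta$ be its double. If a $K$-solution satisfies $\|V\|_{L^2(2\Delta)}\leq\epsilon_0$, then
\[
 \|Y\|_{L^4(\Delta)}^2\leq\frac Cr\,\|Y\|_{L^2(2\Delta)}^2 .
\]
\end{lem}
\begin{proof}
On $2\Delta$ we have $|\mathcal D(a_k,b_k)|\leq C(|V|+1/r)|Y|$ for $k=1,2$. Let $\eta$ be a cut-off supported in $2\Delta$ and equal to $1$ on $\Delta$, with $|\nabla\eta|\leq C/r$. The Cauchy transform maps $L^{4/3}(\R^2)$ into $L^4(\R^2)$, so
\[
 \|\eta Y\|_{L^4}\leq C\epsilon_0\|\eta Y\|_{L^4}+Cr^{-1/2}\|Y\|_{L^2(2\Delta)} .
\]
The first term on the right is absorbed if $\epsilon_0$ is small.
\end{proof}

\section{The sphere and the half-sphere}\label{sec:shapes}
This section is linear. We estimate how large a potential has to be in order to create a small eigenvalue.

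\subsection{Radial potentials}
\begin{prop}\label{prop:radial}
Let $\Gamma:\R\to[0,\infty)$ be continuous, with $\Gamma(t)\geq t-1$ and $\Gamma(t)\geq c(t-1/2)$ for some $c>0$. Let $V\in L^1_{loc}$ be radial, and assume that $H_V\psi=\omega\psi$ for some nonzero $\psi\in H^1$ and $\omega>0$. Then
\[
 \int\Gamma(V)\,dx\geq(4\pi-o(1))\frac{|\log\omega|}{\omega^2}
 \qquad\text{as }\omega\to0,
\]
uniformly in $V$.
\end{prop}
\begin{proof}
We decompose $\psi$ into partial waves \cite[Section 4.6]{thaller}, and take the difference and the sum of the two radial components of one of them. We obtain an integer $k\neq0$ and real functions $f_1,f_2$ on $(0,\infty)$ with $\int(f_1^2+f_2^2)\,dr=1$ and
\begin{equation}\label{eq:radial}
 f_1'+Mf_1=(\omega-k/r)f_2,\qquad f_2'-Mf_2=-(\omega+k/r)f_1 .
\end{equation}
The function $(f_1^2+f_2^2)/r$ is integrable because $\psi\in H^1$. Integrating $(f_1f_2)'$, we get
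\begin{equation}\label{eq:radhardy}
 \int_0^\infty\frac{|k|}r(f_1^2+f_2^2)\,dr\leq\omega .
\end{equation}
Fix $\eta\in(0,1/4)$ and set $L=|\log\omega|$, $R=|k|/\omega$ and $r_1=(1-2\eta)R$. We claim that
\begin{equation}\label{eq:drop}
 \int_{r_1}^\infty\Gamma(V)\,dr>(1-\eta)L
\end{equation}
for $\omega$ small, depending only on $\eta$ and $c$. The proposition follows on multiplying by $4\pi r_1^2$, since $\eta$ is arbitrary.

Suppose that \eqref{eq:drop} fails. For $r_1\leq t\leq r$, the two assumptions on $\Gamma$ give
\[
 \exp\Big(-\int_t^rM\Big)\leq g(r-t),\qquad
 g(\tau)=\min\big(\omega^{\eta-1},e^{L/c-\tau/2}\big).
\]
We have $\int_0^\infty g\leq CL\omega^{\eta-1}$. Let $\theta$ be $0$ on $(0,r_1]$, $1$ on $[(1-\eta)R,\infty)$ and affine in between. By \eqref{eq:radial},
\[
 |(\theta f_1)'+M\theta f_1|+|(\theta f_2)'-M\theta f_2|\leq C_\eta\,\omega\,(|f_1|+|f_2|).
\]
We use the variation of constants formula from $r_1$ for $\theta f_1$, and from $+\infty$ for $\theta f_2$. Both kernels are bounded by $g$, so Young's inequality yields
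\[
 \|\theta f_1\|_{L^2}+\|\theta f_2\|_{L^2}\leq C_\eta L\omega^\eta=o(1).
\]
Thus $f_1^2+f_2^2$ has mass $1-o(1)$ in $(0,(1-\eta)R)$. On this interval $|k|/r\geq\omega/(1-\eta)$, which contradicts \eqref{eq:radhardy}.
\end{proof}

\subsection{A potential carried by a half-sphere}
For an axial potential, we define
\[
 \lambda_*(V)=\inf\{\|A_V\varphi\|:\varphi\in\mathcal S,\ \|\varphi\|=1\}.
\]
\begin{prop}\label{prop:bowl}
Let $\eta>0$. There are compactly supported axial potentials $V_R$ with $0\leq V_R\leq3$ such that, as $R\to\infty$,
\[
 \lambda_*(V_R)\leq\frac{1+o(1)}R,\qquad
 P(V_R)=(1+\eta+o(1))\,2\pi\Lambda R^2\log R .
\]
\end{prop}
\begin{proof}
Define $\ell$ by $2\kappa\ell=(1+\eta)\log R$, and let $T=R^{1/4}$. The transverse profile is
\[
 w(t)=e^{-\kappa(\ell-t)}\ \text{ for }t\leq\ell,\qquad
 w(t)=e^{-(t-\ell)}\ \text{ for }t\geq\ell .
\]
The number $I_0=\int_\R w^2$ does not depend on $\ell$, and
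\begin{equation}\label{eq:w}
 w'+\big(1-(1+\kappa)\one_{\{|t|<\ell\}}\big)w=0\quad\text{on }(-\ell,\infty).
\end{equation}
Let $\theta_0$ be $0$ on $(-\infty,1]$, $1$ on $[2,\infty)$ and affine in between. For $z\geq0$ we set $\hat z=\min(z,1)$ and
\[
 \theta(t,z)=\big(1-\theta_0(t-T)\big)\big((1-\hat z)\theta_0(t)+\hat z\,\theta_0(t+\ell+1)\big).
\]
This function vanishes unless $-\ell<t<T+2$, and it equals $1$ for $2\leq t\leq T$. Its gradient is bounded and is supported in
\begin{equation}\label{eq:supp}
 \{t\leq1-\ell\}\cup\{t\geq T\}\cup\{t\leq2,\ z\leq1\}.
\end{equation}

\emph{The region $z\geq0$.} Let $t=r-R$ and $e_\pm=\frac12(1\pm\sigma\cdot x/r)e$. These two spinors are pointwise orthogonal, $|e_+|^2+|e_-|^2=1$, and they have real profiles in the sector $j=1/2$. For a function $g(r)$,
\[
 \sigma\cdot\nabla\Big(\frac gr\,e_\pm\Big)=\pm\frac{g'}re_\pm\pm\frac g{r^2}e_\mp .
\]
We set
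\[
 V_R=(1+\kappa)\one_{\{|t|<\ell\}},\qquad
 \varphi=\frac1r\big(w(t)\theta(t,z)e_+-w(-t)\theta(-t,z)e_-\big).
\]
Then $\int_{z>0}|\varphi|^2=2\pi I_0+o(1)$. By \eqref{eq:w},
\[
 A_{V_R}\varphi=\frac1{r^2}\big(w(t)\theta(t,z)e_-+w(-t)\theta(-t,z)e_+\big)+\mathcal R,
\]
where $\mathcal R$ collects the derivatives of $\theta$. The squared norm of the first term is at most $(2\pi I_0+o(1))R^{-2}$. On the spheres involved, the strip $0\leq z\leq1$ has solid angle $O(1/R)$. Hence \eqref{eq:supp} gives
\[
 \int_{z>0}|\mathcal R|^2\leq C\big(e^{-4\kappa\ell}+e^{-2(T-\ell)}+R^{-1}e^{-2\kappa\ell}\big)=O(R^{-2-\eta}).
\]

\emph{The region $z\leq0$.} We use polar coordinates about the rim,
\[
 (\rho-R,z)=d\,(\sin\tau,\cos\tau),\qquad \pi/2\leq\tau\leq3\pi/2 .
\]
The vector $\xi(\tau)=(\cos(\tau/2),\sin(\tau/2))$ satisfies
\begin{equation}\label{eq:rim}
 \mathcal D\big(g(d)\xi(\tau)\big)=\Big(g'(d)+\frac{g(d)}{2d}\Big)\xi(\tau).
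\end{equation}
We set
\[
 V_R=(1+\kappa)\one_{\{d<\ell\}}+\frac1{2d}\one_{\{1<d<T+2\}},
\]
and we give $\varphi$ the profile $w(d)\theta(d,0)\xi(\tau)/(\sqrt2\rho)$. On $\{z=0\}$ the profiles of $e_+$ and $-e_-$ are $\xi(\pi/2)/\sqrt2$ and $\xi(3\pi/2)/\sqrt2$. So the two definitions of $\varphi$ agree there, and $\varphi\in\mathcal S$.

By \eqref{eq:w} and \eqref{eq:rim}, the only contributions to $A_{V_R}\varphi$ come from the derivative of $1/\rho$, from the term $b/\rho$ in \eqref{eq:profile}, and from the cut-off. Therefore
\[
 \int_{z<0}|A_{V_R}\varphi|^2
 \leq C\big(\ell R^{-3}+R^{-1}e^{-2\kappa\ell}+e^{-2(T-\ell)}\big)=o(R^{-2}).
\]
This proves the bound on $\lambda_*(V_R)$.

The region $z<0$ contributes $O(RT^2)=O(R^{3/2})$ to $P(V_R)$. The region $z>0$ contributes $(1+o(1))\,4\pi R^2\ell\,(1+\kappa)^p/p$. We conclude with $(1+\kappa)^p/(p\kappa)=\Lambda$.
\end{proof}

\section{Uniform estimates for the truncated problem}\label{sec:bounds}
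The constants in the two results of this section do not depend on $K$.

\subsection{The charge}
\begin{lem}\label{lem:charge}
A $K$-solution of frequency $\omega$ with $P(V)\leq P_0$ satisfies $Q\leq C(\kappa,\omega,P_0)$.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem:virial} with $G=G_K(s)$. Since $(1-V)s\leq0$ unless $0<s<1$,
\begin{equation}\label{eq:Qvirial}
 \omega Q=\int(1-V)s+3P(V)\leq\int\min(1,|\psi|^2)+3P_0 .
\end{equation}
We shall show that most of the charge lies in a set of bounded volume.

By \eqref{eq:susy}, $M|\psi|^2+\dive Z=\omega s$, where $Z=\frac14\big((\varphi,\sigma\varphi)-(\chi,\sigma\chi)\big)$. Thus, for every bounded Lipschitz function $\eta\geq0$,
\begin{equation}\label{eq:beta}
 (1-\omega)\int\eta|\psi|^2\leq\int\big(\eta|V|+|\nabla\eta|\big)|\psi|^2 .
\end{equation}
Fix $\epsilon\in(0,1)$ and let $\rho_0=\epsilon e^{-1/\epsilon}$. We cover $\{\rho\geq\rho_0\}\subset\Pi$ by discs $\Delta$ of radius $r=\rho_0/3$, centered in this set, whose doubles have bounded overlap. Call $\Delta$ bad if $\|V\|_{L^2(2\Delta)}>\min(\epsilon_0,\epsilon r)$. On the other discs, Lemma \ref{lem:local} gives
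\[
 \int_\Delta|V||Y|^2\leq C\epsilon\int_{2\Delta}|Y|^2 .
\]
This remains true with the weight $\rho$, which varies by a factor at most $5$ on $2\Delta$.

A bad disc centered at distance $\rho$ from the axis contributes at least $c(\kappa,\epsilon)\rho$ to $P(V)$. So the number of bad discs and their distance to the axis are bounded in terms of $\kappa,\epsilon,P_0$. Let $\mathcal B\subset\R^3$ be the solid of revolution they generate, and let $\mathcal B'$ be its $1/\epsilon$-neighborhood. Then $|\mathcal B'|\leq C(\kappa,\epsilon,P_0)$. We use \eqref{eq:beta} with
\[
 \eta=\min\big(1,\epsilon\log_+(\rho/\rho_0)\big)\,\min\big(1,\epsilon\operatorname{dist}(x,\mathcal B)\big).
\]
Since $|\nabla\eta|\leq\epsilon(1+1/\rho)$, Lemma \ref{lem:hardy} gives $(1-\omega)\int\eta|\psi|^2\leq C\epsilon Q$, with $C$ absolute. The same lemma shows that the charge in $\{\rho\leq\epsilon\}$ is at most $2\epsilon Q$. As $\eta=1$ outside $\mathcal B'\cup\{\rho\leq\epsilon\}$, inequality \eqref{eq:Qvirial} becomes
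\[
 \omega Q\leq|\mathcal B'|+\frac{C\epsilon}{1-\omega}Q+3P_0 .
\]
It remains to choose $\epsilon$ small in terms of $\omega$.
\end{proof}

\subsection{The amplitude}
\begin{prop}\label{prop:bound}
A $K$-solution with $Q\leq Q_0$ satisfies $\|\psi\|_{L^\infty}\leq C(\kappa,Q_0)$.
\end{prop}
In the rest of this section we fix such a solution and set $N=\max|Y|^2$. We may assume that $N$ is large, and then $|V|\leq N$. The constants $C$ depend only on $\kappa$ and $Q_0$.

The first lemma shows that the norm of $V$ which is critical in the plane grows very slowly with $N$. Its integral does not carry the weight $\rho$ of the volume element.
\begin{lem}\label{lem:log}
We have $\int_\Pi|V|^p\leq C(\log N)^{1/2}$.
\end{lem}
\begin{proof}
Let $n_a(\rho)=\int|a|^2dz$ and $n_b(\rho)=\int|b|^2dz$. Integrating \eqref{eq:flux} over $(\rho,\infty)\times\R$, we find
\[
 n_a(\rho)-n_b(\rho)+2\int_\rho^\infty\frac{n_b(t)}t\,dt\leq C .
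\]
Since $be^{i\vartheta}\in H^1(\R^3)$, the function $n_b/\rho$ is integrable, and so $\liminf_{\rho\to0}n_b=0$. It follows that
\begin{equation}\label{eq:nab}
 \int_0^\infty\frac{n_b}\rho\,d\rho\leq C,\qquad n_a\leq C+n_b .
\end{equation}

We deduce that
\begin{equation}\label{eq:ab}
 \int_\Pi\frac{|a||b|}\rho\leq C(\log N)^{1/2}.
\end{equation}
On $\{\rho\geq N^{-8}\}$ this follows from the Cauchy--Schwarz inequality, because \eqref{eq:flux} and \eqref{eq:nab} give $\int_{N^{-8}}^\infty n_a\,d\rho/\rho\leq C\log N$. Near the axis we use $|\alpha\cdot\nabla\psi|\leq3N|\psi|$. The interior elliptic estimates in $L^2$ and then in $L^6$ yield
\[
 \|\psi\|_{C^{1/2}(B(x,1))}\leq CN^2\|\psi\|_{L^2(B(x,3))}.
\]
By continuity $b$ vanishes on the axis. Hence, for $\rho<1$,
\[
 |a||b|(\rho,z)\leq C\rho^{1/2}N^4\|\psi\|^2_{L^2(B((0,0,z),3))},
\]
and the region $\{\rho<N^{-8}\}$ contributes at most $C$ to \eqref{eq:ab}.

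It is now enough to prove the identity
\begin{equation}\label{eq:translation}
 \frac1p\int_\Pi|V|^p=\int_\Pi\frac X{2\rho},
\end{equation}
which comes from translations in the variable $\rho$. Let $U=\sqrt\rho\,Y=(U_1,\dots,U_4)$. System \eqref{eq:system} takes the form
\[
 J_1\partial_\rho U+J_2\partial_zU+\nabla_Uh(\rho,U)=0,
\]
where $J_1U=(-U_4,-U_3,U_2,U_1)$ and $J_2U=(-U_3,U_4,U_1,-U_2)$ are skew-symmetric and
\[
 h=\frac{U_2U_3-U_1U_4}{2\rho}+U_1U_3+U_2U_4
 -\rho\,G_K\Big(\frac{U_1U_3+U_2U_4}\rho\Big)-\frac\omega2|U|^2 .
\]
The partial derivative of $h$ with respect to its first argument is
\[
 h_\rho=-\frac X{2\rho}-G_K(s)+sV=\frac{|V|^p}p-\frac X{2\rho}.
\]
Let $\eta(\rho)$ be $0$ for $\rho\leq\epsilon$, $1$ for $\rho\geq2\epsilon$ and affine in between. We have $U\in H^1(\{\rho>\epsilon\})$. Multiplying the system by $\eta\,\partial_\rho U$ and integrating by parts, we get
\[
 \int_\Pi\eta h_\rho=-\int_\Pi\eta'\Big(h+\frac12J_2\partial_zU\cdot U\Big).
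\]
The right-hand side is bounded by a constant, which may depend on $K$, times
\[
 \int_{\{\epsilon<\rho<2\epsilon\}}\Big(\frac{|a||b|}\rho+|Y|^2+|Y||\partial_zY|\Big).
\]
The first two terms are integrable on $\Pi$. The integral of the third is at most
\[
 \Big(\int_\epsilon^{2\epsilon}\frac{n_a+n_b}\rho\,d\rho\Big)^{1/2}
 \Big(\int_{\{\rho<2\epsilon\}}\rho|\partial_zY|^2\Big)^{1/2},
\]
which tends to $0$ with $\epsilon$ by \eqref{eq:nab}. This proves \eqref{eq:translation}.
\end{proof}

We next study the solution near a point $(0,z_0)$ of the axis. Let $D_r\subset\Pi$ be the half-disc of radius $r$ centered at this point, and let $I(r)=\int_{D_r}|Y|^2$. The scaling of the cubic equation corresponds to $I(r)\sim r$. The following lemma improves on this rate.
\begin{lem}\label{lem:decay}
There is an absolute constant $\nu\in(0,1)$ such that
\[
 I(r)\leq r^{1+\nu}\exp\big(C(\log N)^{1/2}\big)
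 \qquad\text{for }0<r\leq1\text{ and }z_0\in\R .
\]
\end{lem}
\begin{proof}
The planar vector field $W=(|b|^2-|a|^2,\,2a\cdot b)$ satisfies $|W|\leq|Y|^2$. By \eqref{eq:flux},
\[
 \dive_{\rho,z}(\rho W)+|Y|^2=4\omega\rho X\leq2\rho|Y|^2 .
\]
We integrate over $D_r$. There is no flux through the axis, since $Y$ is bounded. Denoting by $\partial'D_r$ the half-circle, we obtain $I(r)\leq\int_{\partial'D_r}\rho|Y|^2+2rI(r)$. So the function $J(r)=e^{2r}I(r)/r$ satisfies
\begin{equation}\label{eq:mono}
 J'(r)\geq\frac1{r^2}\int_{\partial'D_r}(r-\rho)|Y|^2\geq0,\qquad J(1)\leq C .
\end{equation}

We claim that there is an absolute constant $\gamma\in(0,1/10)$ such that, for $r\leq1/100$,
\begin{equation}\label{eq:gain}
 \|V\|_{L^2(D_{2r}\setminus D_{r/4})}\leq\epsilon_0
 \quad\Longrightarrow\quad J(r/4)\leq(1-\gamma)J(2r).
\end{equation}
Assume that the hypothesis holds and that the conclusion fails. By monotonicity,
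\[
 \int_{D_r\setminus D_{r/2}}|Y|^2\geq\Big(e^{-2r}(1-\gamma)-\frac12\Big)rJ(2r)\geq\frac13rJ(2r)>0 .
\]
Let $\delta<1/20$, and split $D_r\setminus D_{r/2}$ into the part $\Sigma$ where $|z-z_0|\leq\delta r$ and the rest $\Sigma'$. The set $\Sigma$ is covered by a fixed number of discs of radius $r/10$ to which Lemma \ref{lem:local} applies. Hence
\[
 \int_\Sigma|Y|^2\leq C_1|\Sigma|^{1/2}r^{-1}I(2r)\leq C_2\delta^{1/2}rJ(2r),
\]
with $C_1,C_2$ absolute. At a point of $\Sigma'$ at distance $t$ from $(0,z_0)$ we have $t-\rho\geq\delta^2r/2$. So \eqref{eq:mono} gives
\[
 \int_{\Sigma'}|Y|^2\leq\frac{2r}{\delta^2}\big(J(r)-J(r/2)\big)\leq\frac{2\gamma}{\delta^2}\,rJ(2r).
\]
Thus $1/3\leq C_2\delta^{1/2}+2\gamma\delta^{-2}$, which is false if we choose first $\delta$ and then $\gamma$ small. This proves \eqref{eq:gain}.

The half-annuli in \eqref{eq:gain} with $r=8^{-n}/100$, $n\geq0$, are disjoint. Since $V^2\leq1+|V|^p$, Lemma \ref{lem:log} shows that the hypothesis of \eqref{eq:gain} fails for at most $C(\log N)^{1/2}$ of them. We use the monotonicity of $J$ on these, and \eqref{eq:gain} on all the others. The lemma follows with $8^{-\nu}=1-\gamma$.
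\end{proof}

To conclude, we combine the similarity principle for generalized analytic functions \cite{vekua} with a logarithmic estimate in the spirit of Brezis and Gallou\"et \cite{BG}.
\begin{proof}[Proof of Proposition \ref{prop:bound}]
Let $(\rho_*,z_0)$ be a point where $|Y|^2=N$.

Suppose first that $\rho_*\leq1/N$. After a dilation by the factor $N$, the function $N^{-1/2}\psi$ and its image under $\alpha\cdot\nabla$ are bounded by absolute constants. It is therefore uniformly H\"older continuous, and $|Y|^2\geq N/2$ within distance $c/N$ of $(\rho_*,z_0)$. Lemma \ref{lem:decay} gives
\[
 c'/N\leq I(2/N)\leq N^{-1-\nu}\exp\big(C(\log N)^{1/2}\big),
\]
so $N\leq C$.

Suppose now that $\rho_*>1/N$. Let $\Delta$ be the disc of radius $r=\min(\rho_*/2,N^{-1/10})$ centered at $(\rho_*,z_0)$. We use the complex variable $\zeta=z+i\rho$. By \eqref{eq:system}, each of the two functions $f=a_k-ib_k$ satisfies on $\Delta$ an equation
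\[
 \partial_{\bar\zeta}f=g_1f+g_0,\qquad |g_1|\leq|V|+2/r,\qquad|g_0|\leq N^{1/2}.
\]
Let $g$ be the Cauchy transform of $g_1\one_\Delta$. To estimate the contribution of $V$ to $g$, we use $|V|\leq N$ within distance $1/N$ of the singularity, and the Cauchy--Schwarz inequality elsewhere. With Lemma \ref{lem:log}, we obtain on $\Delta$
\[
 |g|\leq C+C\|V\|_{L^2(\Delta)}(\log N)^{1/2}\leq C(\log N)^{3/4}.
\]
We have $\partial_{\bar\zeta}(e^{-g}f)=e^{-g}g_0$. The Cauchy--Pompeiu formula at the center of $\Delta$, averaged over concentric circles, then yields
\[
 N\leq\exp\big(C(\log N)^{3/4}\big)\Big(\frac1{r^2}\int_\Delta|Y|^2+r^2N\Big).
\]
Here $r^2N\leq N^{4/5}$. If $r=N^{-1/10}$, then $r^{-2}\int_\Delta|Y|^2\leq CN^{1/5}$ by \eqref{eq:flux}. If $r=\rho_*/2$, then Lemma \ref{lem:decay} gives
\[
 \frac1{r^2}\int_\Delta|Y|^2\leq\frac{4I(2\rho_*)}{\rho_*^2}\leq N^{1-\nu}\exp\big(C(\log N)^{1/2}\big).
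\]
In both cases $N^{\min(\nu,1/5)}\leq\exp\big(C(\log N)^{3/4}\big)$, so $N\leq C$.
\end{proof}

\section{Proof of the existence of non-radial solutions to problem \eqref{eq:stat}}\label{sec:exist}
As in \cite{LT2,GV}, we minimize over the potential rather than over the spinor. Let $\mathcal V_K$ be the convex set of the axial $V\in L^p(\R^3)$ with $|V|\leq K$.

If $V\in\mathcal V_K$ and $\lambda_*(V)<1$, then $\lambda_*(V)$ is an eigenvalue of $H_V$ in the sector $j=1/2$. It is positive by Lemma \ref{lem:hardy}. Since the coefficients of \eqref{eq:profile} are real, \eqref{eq:susy} has a solution with $\omega=\lambda_*(V)$, $\varphi,\chi\in\mathcal S$ and $\|\varphi\|=\|\chi\|=1$. We call $(\varphi,\chi)$ a \emph{first pair} of $V$.

\begin{lem}\label{lem:compact}
Let $(V_n)\subset\mathcal V_K$ be bounded in $L^p$, with $\lambda_*(V_n)\to l<1$. Then there is $V\in\mathcal V_K$ such that $\lambda_*(V)\leq l$ and $P(V)\leq\limsup P(V_n)$.
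\end{lem}
\begin{proof}
First pairs $(\varphi_n,\chi_n)$ of the $V_n$ are bounded in $H^1$, and $\|V_n\varphi_n\|\geq1-\lambda_*(V_n)$. The sequence $(V_n)$ is bounded in $L^r$ for $r=\max(p,4)$. So $\varphi_n$ stays away from $0$ in $L^{2r/(r-2)}$, and this exponent lies in $(2,6)$. By the vanishing lemma of Lions \cite[Lemma I.1]{lions}, there are unit balls on which $\int|\varphi_n|^2\geq c>0$. As $|\varphi_n|$ is axial and normalized, these balls remain at bounded distance from the axis.

After translations along the axis and extraction, $(V_n,\varphi_n,\chi_n)$ converges weakly in $L^p\times H^1\times H^1$ to some $(V,\varphi,\chi)$. By the Rellich theorem $\varphi\neq0$, and \eqref{eq:susy} holds with $\omega=l$. Hence $\|A_V\varphi\|^2=l^2\|\varphi\|^2$. The bound on $P(V)$ follows from lower semicontinuity.
\end{proof}

\begin{lem}\label{lem:min}
Let $K\geq3$.
\begin{enumerate}[(i)]
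\item Let $q>0$. If $\inf_{\mathcal V_K}(q\lambda_*+P)<q$, the infimum is attained by the potential $V$ of a $K$-solution of charge $q$ and frequency $\lambda_*(V)$.
\item Let $0<\omega<1$. The infimum of $P$ over $\{V\in\mathcal V_K:\lambda_*(V)\leq\omega\}$ is attained by the potential of a $K$-solution of frequency $\omega$.
\end{enumerate}
\end{lem}
\begin{proof}
The set in (ii) is not empty by Proposition \ref{prop:bowl}. In both cases Lemma \ref{lem:compact} provides a minimizer $V$. Let $(\varphi,\chi)$ be a first pair of $V$ and let $s_0=\re(\chi,\varphi)$. The convex function $W\mapsto\|A_W\varphi\|$ is at least $\lambda_*(W)$, with equality at $V$. Its derivative at $V$ in the direction $W-V$ is $-\int(W-V)s_0$.

In case (i), $V$ therefore minimizes $q\|A_W\varphi\|+P(W)$ over $W\in\mathcal V_K$. This gives
\[
 \int\big(|V|^{p-2}V-qs_0\big)(W-V)\geq0\quad\text{for all }W\in\mathcal V_K,
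\]
that is, $V=F_K(qs_0)$. So $\sqrt q\,(\varphi,\chi)$ defines a $K$-solution of charge $q$.

In case (ii), $V\neq0$. We have $\lambda_*(V)=\omega$, since otherwise $tV$ would be a better competitor for some $t<1$. We claim that $\|A_W\varphi\|<\omega$ for some $W\in\mathcal V_K$. If not, $\int(W-V)s_0\leq0$ for all $W\in\mathcal V_K$, so $V=K\sgn s_0$ almost everywhere on $\{s_0\neq0\}$. Lemma \ref{lem:virial} with $G=K|s_0|$ then gives $\omega=\int(s_0-K|s_0|)\leq0$, a contradiction.

Thus the convex problem of minimizing $P(W)$ over $\mathcal V_K$ under the constraint $\|A_W\varphi\|\leq\omega$ satisfies Slater's condition. Its solution $V$ minimizes $q\|A_W\varphi\|+P(W)$ for some $q\geq0$, and $q>0$ because $V\neq0$. We conclude as in case (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct the axial waves. Fix $\omega\in(0,1)$ and take the $K$-solutions of Lemma \ref{lem:min}(ii). Their potentials satisfy $P(V)\leq P(V_R)$ whenever $\lambda_*(V_R)\leq\omega$, for every $K\geq3$. By Lemma \ref{lem:charge} and Proposition \ref{prop:bound}, these solutions are bounded in $L^\infty$ independently of $K$. For $K$ large we therefore have $F_K(s)=F(s)$, and we obtain a bounded axial solitary wave $\psi_\omega$. For small $\omega$ we may take $R=(1+\eta)/\omega$ in Proposition \ref{prop:bowl}. Since $\eta>0$ is arbitrary, \eqref{eq:SE} gives the upper bound in (i).

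For large $q$, define $R$ by $R^3=3q/(4\pi\Lambda\log q)$. Then
\[
 q\lambda_*(V_R)+P(V_R)\leq(1+\eta+o(1))\frac{3q}{2R}
 =(1+\eta+o(1))\Big(\frac{9\pi\Lambda}2q^2\log q\Big)^{1/3}<q .
\]
Lemma \ref{lem:min}(i) and Proposition \ref{prop:bound} provide, for $K$ large, a bounded axial solitary wave $\psi^q$ of charge $q$. By \eqref{eq:SE} it satisfies the upper bound in (ii). When $\kappa=1$, bounded solutions of \eqref{eq:stat} are smooth by elliptic regularity.

Let now $\psi$ be a radial solitary wave. Young's inequality gives
\[
 \frac{|t|^p}p\geq\Lambda t-\frac{\Lambda^{1+\kappa}}{1+\kappa}=\Lambda(t-1).
\]
So Proposition \ref{prop:radial} applies to $\Gamma(t)=|t|^p/(p\Lambda)$, and this is the lower bound in (i).

Suppose that $\psi$ has a large charge $q$. We may assume that $E\leq q^{2/3}\log q$. Then $\omega\leq q^{-1/3}\log q$ by \eqref{eq:SE}, and (i) gives
\[
 E\geq\omega q+\frac B{\omega^2},\qquad B=\Big(\frac{4\pi\Lambda}3-o(1)\Big)\log q .
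\]
The inequality of arithmetic and geometric means yields $E^3\geq\frac{27}4Bq^2$, which is the lower bound in (ii).

Finally, $Q\geq\int|s|=\int|V|^{1/\kappa}$. Proposition \ref{prop:radial} with $\Gamma(t)=|t|^{1/\kappa}$ shows that the charge of the radial waves tends uniformly to infinity as $\omega\to0$. So (iii) follows from (i) and (ii).
\end{proof}

\section{Zero modes and the loss of axial symmetry}\label{sec:zero}
\subsection{Construction of a zero mode}
It is easy to make $\sigma\cdot\nabla+M$ singular if $M$ is allowed to be complex. We shall show that a real mass with fast oscillations can imitate a complex one, at the fourth order of a two-scale expansion. We denote by $\langle\cdot\rangle$ the mean of a periodic function. The next lemma is a calculation, given in the appendix.

\begin{lem}\label{lem:cell}
Choose a sign, and let
\[
 h(y)=2\cos y_1+2\cos y_2+2\cos(y_1+y_3)\pm2\sin(2y_1+y_2+y_3).
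\]
Let $u_0=I$. There are trigonometric polynomials $u_1,\dots,u_4$ with values in the $2\times2$ matrices such that
\[
 \sigma\cdot\nabla u_n+hu_{n-1}=0\quad(n=1,2,3),\qquad
 \sigma\cdot\nabla u_4+hu_3=\pm\frac{2i}9I .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
It is equivalent to find a kernel for $A_V$. If $V\leq1$ and $A_V\varphi=0$, then $0=\re\int(\varphi,A_V\varphi)=\int M|\varphi|^2$. Hence $M\varphi=0$, so $\sigma\cdot\nabla\varphi=0$ and $\varphi=0$. This settles the case $\delta=0$. Let now $0<\delta\leq1$.

\emph{Step 1: a complex mass.} Fix a nonzero real function $B\in C_c^\infty(\R^3)$. For $\mu>0$, let $L=\sigma\cdot\nabla+\mu$. The kernel of $L^{-1}$ is $(\mu-\sigma\cdot\nabla)e^{-\mu|x|}/(4\pi|x|)$. It converges in $L^1_{loc}$ to $\sigma\cdot x/(4\pi|x|^3)$ as $\mu\to0$. So $B^2L^{-1}B^2$ converges in norm to a nonzero compact skew-adjoint operator. We fix $\mu$ so small that $B^2L^{-1}B^2$ has a non-real eigenvalue $-1/\zeta_0$. Then
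\[
 T(\zeta)=L+\zeta B^4:H^1\to L^2
\]
is a holomorphic family of Fredholm operators of index zero, invertible at $0$ and not at $\zeta_0$. Its singular points are isolated.

Let $\mathbb D$ be a small closed disc centered at $\zeta_0$ and disjoint from $\R$. We split $H^1$ along $\ker T(\zeta_0)$ and $L^2$ along the range of $T(\zeta_0)$. The infinite-dimensional block of $T(\zeta)$ is invertible on $\mathbb D$. The determinant of its Schur complement is holomorphic and vanishes only at $\zeta_0$, so it has a nonzero winding number on $\partial\mathbb D$. This winding number is stable under small perturbations. Hence there is $\epsilon>0$ with the following property:
\begin{equation}\label{eq:stable}
 \begin{gathered}
 \text{if $\widetilde T$ is continuous on $\mathbb D$ and $\sup_{\mathbb D}\|\widetilde T-T\|_{H^1\to L^2}\leq\epsilon$,}\\
 \text{then $\ker\widetilde T(\zeta)\neq\{0\}$ for some $\zeta\in\mathbb D$.}
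 \end{gathered}
\end{equation}

\emph{Step 2: a real mass.} We choose in Lemma \ref{lem:cell} the sign of $\im\zeta_0$. For $\zeta\in\mathbb D$ and $t>0$, we set $B_\zeta=(9|\im\zeta|/2)^{1/4}B$ and
\[
 M_\zeta=\mu+(\re\zeta)B^4+t^{-3}B_\zeta\,h(x/t^4),\qquad
 U_\zeta=I+\sum_{n=1}^4t^nB_\zeta^n\,u_n(x/t^4).
\]
The function $M_\zeta$ is real and smooth. Uniformly in $x$ and $\zeta$, we have $U_\zeta=I+O(t)$ and
\begin{align*}
 \sigma\cdot\nabla U_\zeta+M_\zeta U_\zeta
 &=\mu+(\re\zeta)B^4+\sum_{n=1}^4t^{n-4}B_\zeta^n\,(\sigma\cdot\nabla u_n+hu_{n-1})(x/t^4)+O(t)\\
 &=\mu+\zeta B^4+O(t).
\end{align*}
So the operator $T_1(\zeta):\varphi\mapsto(\sigma\cdot\nabla+M_\zeta)(U_\zeta\varphi)$ differs from $T(\zeta)$ by $O(t)$ in norm. We fix $t$ so that this difference is at most $\epsilon/2$ and the matrices $U_\zeta(x)$ are invertible. The operator $P_\zeta=T_1(\zeta)-L$ takes its values in the functions supported in $\operatorname{supp}B$.

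\emph{Step 3: the mass at infinity.} Fix $m>\delta^{-1}\sup_{x,\zeta}|M_\zeta(x)|$. For large $R$, let $\theta_R$ be a smooth function with values in $[0,1]$, equal to $0$ for $|x|\leq R$ and to $1$ for $|x|\geq2R$. The operator $L_R=L+(m-\mu)\theta_R$ has real part at least $\mu$, so $\|L_R^{-1}\|_{L^2\to L^2}\leq1/\mu$.

Let $f$ be supported in $\operatorname{supp}B$ and let $\varphi=L_R^{-1}f$. Let $\eta$ be $0$ for $|x|\leq R/2$ and $1$ for $|x|\geq R$, with $|\nabla\eta|\leq2/R$. Then $L_R(\eta\varphi)=(\sigma\cdot\nabla\eta)\varphi$, which gives $\|\theta_RL_R^{-1}f\|\leq2\mu^{-2}R^{-1}\|f\|$. Therefore, for $R$ large, \eqref{eq:stable} applies to
\[
 \widetilde T(\zeta)=LL_R^{-1}(L_R+P_\zeta)=T_1(\zeta)-(m-\mu)\theta_RL_R^{-1}P_\zeta .
\]
We obtain $\zeta\in\mathbb D$ and $\varphi\neq0$ with $(L_R+P_\zeta)\varphi=0$. This means that $U_\zeta\varphi$ is in the kernel of $\sigma\cdot\nabla+\widetilde M$, where $\widetilde M=M_\zeta+(m-\mu)\theta_R$. We have $-\delta m\leq\widetilde M\leq m$, and $\widetilde M=m$ outside a compact set. The potential $V(x)=1-\widetilde M(x/m)/m$ has the required properties.
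\end{proof}

\subsection{Consequences for ground states}
\begin{lem}\label{lem:axial}
Let $3<r<\infty$. There is $c>0$ such that every axial $V\in L^r$ with $\lambda(V)<1/30$ satisfies $\lambda(V)\int|V|^r\geq c$.
\end{lem}
\begin{proof}
Let $\lambda=\lambda(V)=\|A_V\varphi\|$ with $\|\varphi\|=1$. By Lemma \ref{lem:hardy}, $\lambda>0$ and the mass of $|\varphi|^2$ in $\{\rho\leq1/(4\lambda)\}$ is at most $1/2$. Let $\eta(\rho)$ be $0$ for $\rho\leq1/(8\lambda)$, $1$ for $\rho\geq1/(4\lambda)$ and affine in between. Then $\|\eta\varphi\|\geq1/\sqrt2$ and $\|A_V(\eta\varphi)\|\leq9\lambda<3/10$.

Suppose that $\|V\|_{L^r}\leq\epsilon$ on each unit lattice cube meeting the support of $\eta$. If $\epsilon=\epsilon(r)$ is small, the Sobolev inequality on these cubes gives $\|V\eta\varphi\|\leq\frac12\|A_0(\eta\varphi)\|$. Then $\|A_V(\eta\varphi)\|\geq1/(2\sqrt2)$, a contradiction. So $\|V\|_{L^r}>\epsilon$ on one of these cubes. This cube has at least $c/\lambda$ disjoint images under rotations about the axis.
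\end{proof}

We shall use \cite[Theorem 1.1]{GV} in the following form. In dimension $n=2$ or $3$, if $p>n$ and $0<\omega<1$, there is a solitary wave of frequency $\omega$ whose action is
\begin{equation}\label{eq:GV}
 \min\{P(V):V\in L^p(\R^n,\R),\ \lambda(V)\leq\omega\}.
\end{equation}
By \eqref{eq:SE}, this is the action of every action ground state.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Here $p>3$. Let $V_*$ be given by Theorem \ref{thm:zero}. Since $\lambda(V_*)=0$, the minimum \eqref{eq:GV} is at most $P(V_*)$ for every $\omega$. Lemma \ref{lem:axial} with $r=p$ gives $S\geq c/\omega$ for the axial solitary waves of small frequency. So no action ground state is axial when $\omega$ is small.

The isometries which preserve $s\in L^1\setminus\{0\}$ form a closed group. This group is compact, because a ball carrying more than half of $\int|s|$ has to meet each of its images. It therefore fixes a point. An infinite closed subgroup of $O(3)$ contains all rotations about some axis, so the group is finite.
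\end{proof}

In the soliton bag model \cite{FL}, $n$ quarks in the lowest level interact with a real scalar field $\Phi\in H^1(\R^3)$. The ground states minimize
\[
 \mathcal E_g(\Phi)=n\lambda(-g\Phi)+\int\Big(\frac{|\nabla\Phi|^2}2+\mathcal U(\Phi)\Big).
\]
As in \cite{LT2}, we assume that $\mathcal U$ is $C^1$, with $\mathcal U(0)=0$, $\mathcal U(t)\geq ct^2$ and $|\mathcal U'(t)|\leq C(|t|+|t|^r)$ for some $r\in(1,5)$. It is proved there that $\mathcal E_g$ has a minimizer when the coupling constant $g$ is large.
\begin{cor}\label{cor:bag}
For $g$ large, no minimizer of $\mathcal E_g$ is invariant under all rotations about a line.
\end{cor}
\begin{proof}
We have $\mathcal E_g(-V_*/g)\leq C/g^2$. If $\Phi$ is a minimizer, the potential $V=-g\Phi$ thus satisfies $\|V\|_{H^1}\leq C$ and $\lambda(V)\leq C/g^2$. By Lemma \ref{lem:axial} with $r=4$, it cannot be axial when $g$ is large.
\end{proof}

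\section{The planar model}\label{sec:plane}
We consider \eqref{eq:stat} for $\psi\in H^1(\R^2,\C^2)$, with $\alpha=(\sigma_1,\sigma_2)$ and $\beta=\sigma_3$. The sphere and the half-sphere become a circle and a segment.
\begin{thm}\label{thm:plane}
Let $0<\kappa<1$. As $\omega\to0$, the action ground states in the plane satisfy $S\leq(\pi\Lambda/2+o(1))|\log\omega|/\omega$, and the radial solitary waves satisfy $S\geq(\pi\Lambda-o(1))|\log\omega|/\omega$. In particular, no action ground state is radial when $\omega$ is small.
\end{thm}
\begin{proof}
For a radial potential, the partial waves satisfy \eqref{eq:radial} with $k\in\mathbb Z+1/2$. The proof of \eqref{eq:drop} is unchanged. Multiplying by $2\pi r_1\geq(1-2\eta)\pi/\omega$, we get the lower bound.

For the upper bound, we call the coordinates $(\rho,z)\in\R^2$. The operator $\beta H_V$ is conjugate to $\mathcal D+M$ by a constant unitary matrix. We keep $\ell,T,w,\theta,\xi$ from the proof of Proposition \ref{prop:bowl}, and we let $d$ be the distance to $[0,R]\times\{0\}$. We take
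\[
 V=(1+\kappa)\one_{\{d<\ell\}}+\frac1{2d}\one_{\{1<d<T+2,\ \rho\notin[0,R]\}},
\]
so that $P(V)=(1+\eta+o(1))\Lambda R\log R$. For $0\leq\rho\leq R$, let $y=\min(\rho,R-\rho)$ and $\varsigma=\pi(2\rho-R)/(4R)$, and set
\[
 \varphi=\big(w(z)\theta(z,y)\sin\varsigma,\ w(-z)\theta(-z,y)\cos\varsigma\big).
\]
Elsewhere we set $\varphi=w(d)\theta(d,0)\xi(\tau)/\sqrt2$, where the polar angle $\tau$ runs over $[0,\pi]$ about $(R,0)$ and over $[\pi,2\pi]$ about $(0,0)$. This function is continuous, and $\int|\varphi|^2=(1+o(1))RI_0$.

By \eqref{eq:w} and \eqref{eq:rim}, only the derivatives of $\varsigma$ and $\theta$ contribute to $(\mathcal D+M)\varphi$. The squared norms of these contributions are at most $(\pi/2R)^2RI_0$ and $O(R^{-1-\eta})$. Hence $\lambda(V)\leq(1+o(1))\pi/(2R)$. We take $R=(1+\eta)\pi/(2\omega)$ and use \eqref{eq:GV}; recall that $\eta>0$ is arbitrary.
\end{proof}

\appendix
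\section*{Appendix}
\begin{proof}[Proof of Lemma \ref{lem:virial}]
Let $\xi$ be a smooth vector field with compact support. For smooth $\psi$, and then by density for $\psi\in H^1$,
\[
 2\re\int(-i\alpha\cdot\nabla\psi,\xi\cdot\nabla\psi)
 =\re\int\Big(\sum_{k,l}\partial_k\xi_l\,(\psi,-i\alpha_k\partial_l\psi)
 -\dive\xi\,(\psi,-i\alpha\cdot\nabla\psi)\Big).
\]
By the equation, the left-hand side equals $\int\dive\xi\,(s-G-\omega|\psi|^2)$. We take $\xi(x)=x\,\theta(x/R)$, with $\theta\in C_c^\infty$ equal to $1$ near $0$, and let $R\to\infty$. Writing $\mathcal K=\int(\psi,-i\alpha\cdot\nabla\psi)$, we obtain
\[
 2\mathcal K+3\int(s-G)=3\omega Q .
\]
We also have $\mathcal K+\int(1-V)s=\omega Q$. The lemma follows by eliminating $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
The frequencies of $h$ are the vectors
\[
 k_1=(1,0,0),\quad k_2=(0,1,0),\quad k_3=(1,0,1),\quad k_4=-(2,1,1)
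\]
and their opposites. The Fourier coefficients are $\hat h(k_1)=\hat h(k_2)=\hat h(k_3)=1$ and $\hat h(k_4)=\pm i$. The only linear relations between the $k_n$ are the multiples of $k_1+k_2+k_3+k_4=0$.

On functions of mean zero, $\sigma\cdot\nabla$ is inverted by the Fourier multiplier $\mathcal G$ with symbol $g(k)=-i\sigma\cdot k/|k|^2$ and $g(0)=0$. We set $u_n=-\mathcal G(hu_{n-1})$, so that
\[
 \sigma\cdot\nabla u_n+hu_{n-1}=\langle hu_{n-1}\rangle .
\]
We have $\langle h\rangle=0$. Next, $\langle hu_1\rangle=0$ because $g$ is odd, and $\langle hu_2\rangle=0$ because no three frequencies add up to zero. Finally,
\[
 \langle hu_3\rangle=\sum_{q_1+\dots+q_4=0}\hat h(q_1)\cdots\hat h(q_4)\,g(q_4)g(q_1+q_2)g(q_1).
\]
We average each term with the one for $(q_4,q_3,q_2,q_1)$, and use
\[
 (\sigma\cdot x)(\sigma\cdot y)(\sigma\cdot z)-(\sigma\cdot z)(\sigma\cdot y)(\sigma\cdot x)=2i\det(x,y,z)I .
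\]
This gives
\[
 \langle hu_3\rangle=-\sum_{\substack{q_1+\dots+q_4=0\\ q_1+q_2\neq0}}
 \hat h(q_1)\cdots\hat h(q_4)\,\frac{\det(q_1,q_2,q_3)}{|q_1|^2|q_1+q_2|^2|q_4|^2}\,I .
\]
The determinant vanishes if the quadruple consists of two opposite pairs. The remaining quadruples are the permutations of $(k_1,\dots,k_4)$ and of $(-k_1,\dots,-k_4)$. For a permutation $\pi$, we have $\det(k_{\pi(1)},k_{\pi(2)},k_{\pi(3)})=\sgn\pi$. Let $w_n=|k_n|^{-2}$, so that $(w_1,\dots,w_4)=(1,1,\frac12,\frac16)$. Then $\langle hu_3\rangle=\mp2i\Sigma I$, where
\begin{align*}
 \Sigma&=\sum_\pi\frac{\sgn\pi\;w_{\pi(1)}w_{\pi(4)}}{|k_{\pi(1)}+k_{\pi(2)}|^2}\\
 &=\frac{2(w_1-w_2)(w_4-w_3)}{|k_1+k_2|^2}-\frac{2(w_1-w_3)(w_4-w_2)}{|k_1+k_3|^2}
 +\frac{2(w_1-w_4)(w_3-w_2)}{|k_1+k_4|^2}\\
 &=0+\frac16-\frac5{18}=-\frac19 .\qedhere
\end{align*}
\end{proof}

\end{document}
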